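\documentclass{amsart}
\usepackage[top=2.8cm,left=2.8cm,right=2.8cm,bottom=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}

\begin{document}

\title{Linear spaces, torsion cycles and the integral Chow groups of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Esnault, Levine and Viehweg proved that the rational Chow group of $k$-cycles on a hypersurface of degree $d$ is generated by a linear space once the dimension exceeds a polynomial in $k$. We show that, for every $d\geq 3$, no polynomial bound suffices with integral coefficients, even for smooth complex hypersurfaces. For $d\geq 4$ the optimal bound is exponential in $k$, with base between $d/4$ and $d$. More generally, for every prime $p<d$, the mod $p$ Chow groups of an arbitrary smooth variety embed into the mod $p$ Chow groups of cycles of very small dimension on a smooth hypersurface of degree $d$.
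\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset \PP^{n+1}$ be a smooth complex hypersurface of degree $d$. When $2k<n$, the Lefschetz hyperplane theorem says that the homology class of a $k$-cycle on $X$ is determined by its degree. When $n$ is large compared with $d$ and $k$, the same is true of its class modulo rational equivalence. The problem is to decide how large $n$ has to be.

With rational coefficients, the first general bound is due to Paranjape \cite{paranjape}. It was then replaced by a polynomial one, which was refined further in \cite{otwinowska}.

\begin{thm}[Esnault--Levine--Viehweg \cite{elv}]\label{thm elv}
Let $X\subset\PP^{n+1}$ be a hypersurface of degree $d\geq 3$. If
\begin{equation}\label{eq elv}
n+1\geq \binom{k+d}{d-1},
\end{equation}
then $\CH_k(X)\otimes\Q\cong \Q$.
\end{thm}

Does this hold with integral coefficients? For $k=0$ it does, by Roitman \cite{roitman}. For $k=1$, Tian--Zong \cite{tz} proved that $\CH_1(X)\cong\Z$ in essentially the same range. Pan \cite{pan} treated $2$-cycles under a stronger assumption on $n$. In the range \eqref{eq elv}, with $2k+1<n$, a $k$-cycle of degree zero is torsion and homologically trivial, and the relevant intermediate Jacobian vanishes. So the classical invariants cannot detect such a cycle. In this paper we show that the answer is nevertheless negative in every degree $d\geq3$, and we determine the type of growth of the correct bound when $d\geq 4$.

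\begin{defn}
Let $N_d(k)$ be the least integer $N$ such that $\CH_k(X)\cong \Z$ for every smooth complex hypersurface $X$ of degree $d$ and dimension at least $N$.
\end{defn}

\subsection{Main results}

\begin{thm}\label{thm main}
Fix $d\geq 3$. There is a constant $c_d$ such that the following hold for all sufficiently large $k$.
\begin{enumerate}
\item If $d\geq 4$ and $p$ is a prime with $2p\leq d$, then
\[
p^k< N_d(k)\leq c_d\, d^k.
\]
In particular $N_d(k)>(d/4)^k$.
\item If $d=3$, then
\[
2^{\sqrt{2k}-2}< N_3(k)\leq c_3\, 3^k.
\]
\end{enumerate}
The lower bounds are given by smooth hypersurfaces satisfying \eqref{eq elv} and carrying a torsion $k$-cycle that is not algebraically equivalent to zero.
\end{thm}

For example, there is a smooth quartic $X\subset\PP^{264}$ containing the Segre variety $\Sigma=(\PP^1)^8$ such that $[\Sigma]-8!\,[\PP^8]$ is a nonzero torsion element of $\CH_8(X)$.

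The lower bounds are the simplest case of a universality statement.

\begin{thm}\label{thm universal}
Let $d\geq 3$, let $p<d$ be a prime and put $q=\max\{2,\,2p+2-d\}$. Let $W$ be a smooth quasi-projective complex variety. There is a constant $C$ with the following property. For every sufficiently large $r$ there are a smooth complex hypersurface $X$ of degree $d$ and dimension $n\geq p^r$, an integer $0\leq m\leq Cr^{q-1}$, and injective homomorphisms
\[
\CH_i(W)/p\hookrightarrow \CH_{i+m}(X)/p\qquad\text{for all } i.
\]
\end{thm}

Schreieder \cite{schreieder griffiths} gave the first varieties whose Griffiths groups have infinite torsion. Together with a theorem of Totaro \cite{totaro}, Theorem \ref{thm universal} shows that this also happens far inside the range of Theorem \ref{thm elv}.

\begin{cor}\label{cor infinite}
Let $d,p,q$ be as above. There are smooth complex hypersurfaces $X$ of degree $d$ and arbitrarily large dimension $n$, and integers $k=O((\log n)^{q-1})$, such that $\CH_k(X)\otimes\Q\cong\Q$, while $\CH_k(X)$ and $\Griff_k(X)$ both contain infinitely many elements of order $p$.
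\end{cor}

The hypersurfaces we construct are special, and we make no claim about the very general one. We also do not know whether $N_3(k)$ grows exponentially.

\subsection{Degeneration along a Segre variety}
Our cycles lie on a cone over $(\PP^1)^r$. We degenerate an affine part of $X$ to a fibration over a torus, in which the cycle becomes a section, after cutting by some auxiliary equations. At infinity the fibres only have points of degree divisible by $p$. Hence the degree of a cycle over the torus is well defined modulo $p$, and this is the invariant that we use.

The degeneration is adapted from B\"ohning--von Bothmer--Pirutka--Zhang \cite{bbpz}. Following work of Hotchkiss \cite{hotchkiss} in higher degree, they proved the stable irrationality of very general quartics by giving weights to the normal coordinates of a Segre variety, so that a diagonal quadratic form appears in the limit. Lemma \ref{lem lift} extends their device to $p$-th powers and to all degrees $d>p$, including cubics. The diagonal forms that we obtain are of the Fermat--Pfister type used by Schreieder \cite{schreieder torsion}, and degenerations of affine open subsets are used by Lange--Zhang \cite{lz}. These papers study the decomposition of the diagonal. The upper bound in Theorem \ref{thm main} is a variant of the classical argument that combines chains of linear spaces with the Tsen--Lang theorem.

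\subsection{Convention and Notation}
\begin{itemize}
\item Varieties are defined over $\C$ unless another field is indicated.
\item $\Griff_k(X)$ is the group of homologically trivial $k$-cycles modulo algebraic equivalence. Over an algebraically closed field, the algebraically trivial classes form a divisible subgroup of $\CH_k(X)$.
\item We write $[r]=\{1,\ldots,r\}$ and identify a subset of $[r]$ with its indicator vector. For $a\in\Z_{\geq0}^r$ we put $s^a=s_1^{a_1}\cdots s_r^{a_r}$.
\item For a flat scheme of finite type over a discrete valuation ring, the \textit{specialization} of a cycle on the generic fibre is the intersection of its closure with the special fibre. It respects rational equivalence, proper push-forward and flat pull-back; see \cite[\S20.3]{fulton}.
\end{itemize}

\section{An invariant of cycles modulo $p$}

In this section we define the invariant on the special fibre of our degeneration. Fix a prime $p$ and a smooth variety $W$.

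Let $T=\Gm^e$. The flat pull-back $\CH_i(W)\rightarrow\CH_{i+e}(W\times T)$ is surjective by homotopy invariance and localization. Specializing the coordinates of $T$ to zero, one at a time, gives a left inverse. So it is an isomorphism, and we use it to identify the two groups. The group $G=\mu_p^e$ acts on $T$ by multiplication, and we let it act trivially on $W$.

\begin{lem}\label{lem no fixed point}
Let $Q$ be a projective scheme on which $G$ acts without fixed points. Let $\gamma$ be a $G$-invariant cycle of dimension $i+e$ on $W\times Q\times T$. Then the push-forward of $\gamma$ to $\CH_{i+e}(W\times T)=\CH_i(W)$ is divisible by $p$.
\end{lem}

\begin{proof}
Specialize the coordinates of $T$ to zero, one at a time. Each step is defined on cycles and commutes with $G$. We obtain a $G$-invariant $i$-cycle $\gamma_0$ on $W\times Q$ whose push-forward to $W$ is the class in question.

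Let $Z$ be a component of $\gamma_0$. If $Z$ is not $G$-stable, then the number of its translates is divisible by $p$. They have the same multiplicity in $\gamma_0$ and the same push-forward. Now suppose that $Z$ is $G$-stable. Its push-forward is zero unless $Z$ is generically finite over its image in $W$. In that case the degree is the number of points of a general fibre. The $p$-group $G$ permutes these points and fixes none of them, so their number is divisible by $p$.
\end{proof}

Let $r\geq1$ and $\ell\geq0$. Put $E=\{0,\ldots,p-1\}^r$ and fix $b_0\in E$. In the affine space with coordinates $s_1,\ldots,s_r$, $u_1,\ldots,u_\ell$, $z_1,\ldots,z_\ell$ and $y_a$ for $a\in E$, let $U$ be the hypersurface defined by
\begin{equation}\label{eq Phi}
\Phi=\sum_{\nu=1}^{\ell}u_\nu z_\nu+\sum_{a\in E}s^a y_a^p+y_{b_0}.
\end{equation}
It contains the affine space $P=\{z=0,\ y=0\}\cong\A^{r+\ell}$.

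\begin{prop}\label{prop invariant}
For every $i$ there is a homomorphism
\[
\psi_0:\CH_{i+r+\ell}(W\times U)\longrightarrow \CH_i(W)/p
\]
such that $\psi_0([Z\times P])=[Z]$ for every $i$-dimensional subvariety $Z\subset W$.
\end{prop}

\begin{proof}
Put $e=r+\ell$, and let $T=\Gm^e$ have coordinates $s_1,\ldots,s_r,\lambda_1,\ldots,\lambda_\ell$. Consider the form
\[
\Theta=\sum_{\nu=1}^\ell\lambda_\nu z_\nu^p+\sum_{a\in E}s^ay_a^p
\]
and the hypersurface $U'=\{\Theta+y_{b_0}=0\}$ in $T\times\A^{\ell+p^r}$.

Given a class on $W\times U$, we restrict it to the open set $s_1\cdots s_r\neq0$ and pull it back to the product with the torus $\Gm^\ell$ of the $\lambda_\nu$. We then intersect with the $\ell$ principal divisors
\[
u_\nu=\lambda_\nu z_\nu^{p-1},\qquad \nu=1,\ldots,\ell.
\]
Their intersection is $W\times U'$. This defines
\[
\rho:\CH_{i+e}(W\times U)\longrightarrow\CH_{i+e}(W\times U').
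\]
On $P$ these divisors are given by $u_\nu=0$. Hence $\rho([Z\times P])=[Z\times T\times\{0\}]$.

Let $\overline{U'}\subset T\times\PP^{\ell+p^r}$ be defined by $\Theta+v^{p-1}y_{b_0}=0$, where $v$ is the homogenizing coordinate. The complement of $U'$ in it is
\[
D=\{\Theta=0\}\subset T\times\PP^{\ell+p^r-1}.
\]
We have the exact sequence
\begin{equation}\label{eq localization}
\CH_{i+e}(W\times D)\longrightarrow\CH_{i+e}(W\times\overline{U'})\longrightarrow\CH_{i+e}(W\times U')\longrightarrow0.
\end{equation}
The middle group maps to $\CH_{i+e}(W\times T)=\CH_i(W)$ by proper push-forward. We claim that cycles on $W\times D$ are sent to $p\,\CH_i(W)$.

Make the base change by the $p$-th power map $T\rightarrow T$, given by $s_j=\tilde s_j^{\,p}$ and $\lambda_\nu=\tilde\lambda_\nu^p$. It is a Galois cover with group $G$, and its pull-back is the identity of $\CH_i(W)$ under our identification. In the coordinates $\tilde z_\nu=\tilde\lambda_\nu z_\nu$ and $\tilde y_a=\tilde s^{\,a}y_a$, the base change of $D$ is $Q\times T$, where
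\[
Q=\Big\{\sum_\nu\tilde z_\nu^{\,p}+\sum_a\tilde y_a^{\,p}=0\Big\}.
\]
The group $G$ acts on these coordinates by pairwise distinct characters. Its fixed points in the projective space are therefore the coordinate points, and none of them lies on $Q$. A cycle on $W\times D$ pulls back to a $G$-invariant cycle on $W\times Q\times T$. Since proper push-forward commutes with flat base change, the claim follows from Lemma \ref{lem no fixed point}.

By \eqref{eq localization}, push-forward now induces a homomorphism $\CH_{i+e}(W\times U')\rightarrow\CH_i(W)/p$. The section $T\times\{0\}$ is closed in $\overline{U'}$, so $[Z\times T\times\{0\}]$ is sent to $[Z]$. We take $\psi_0$ to be the composition of this homomorphism with $\rho$.
\end{proof}

\section{Degenerating hypersurfaces along a Segre variety}\label{sec degeneration}

In this section we realize $W\times U$ as a limit of affine parts of smooth hypersurfaces of degree $d$. Fix $d\geq3$ and a prime $p<d$, and put $q=\max\{2,2p+2-d\}$. Then
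\begin{equation}\label{eq q}
2\leq q\leq p+1\leq d,\qquad 2p+2-q\leq d.
\end{equation}
Let $W\subset\A^M$ be a smooth variety of codimension $c$ whose ideal is generated by $c$ polynomials $g_1(x),\ldots,g_c(x)$ of degree at most two. We allow $c=0$ and $M=0$.

\begin{thm}\label{thm construction}
Assume that $r\geq3$ and $r+1\geq M+c$, and put
\[
\ell=c+\sum_{2\leq j<q}\binom rj.
\]
Let $\Omega$ be an algebraic closure of $\C((\tau))$. There is a smooth hypersurface $X\subset\PP^{n+1}_\Omega$ of degree $d$, with $n+1\geq p^r+r$, and for each $i$ there are homomorphisms
\[
\CH_i(W)\xrightarrow{\ \iota\ }\CH_{i+r+\ell}(X)\xrightarrow{\ \psi\ }\CH_i(W)/p
\]
whose composition is reduction modulo $p$. If $W=\A^M$, then $\iota([W])$ has degree $r!$. If $M=0$ and $q=2$, then $n+1=p^r+r$.
\end{thm}

\subsection{Equations of small degree}
Take a variable $w_S$ for each nonempty subset $S\subset[r]$. Put $w_\emptyset=1$, $s_j=w_{\{j\}}$ and
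\[
\eta_S=w_S-s^S.
\]
The $\eta_S$ with $|S|\geq2$ define the affine part $\Sigma^\circ\cong\A^r$ of the Segre variety $\Sigma=(\PP^1)^r\subset\PP^{2^r-1}$. We call $S$ \textit{small} if $2\leq|S|<q$ and \textit{large} if $|S|\geq q$. We write $S'<S$ if $\sum_{j\in S'}2^j<\sum_{j\in S}2^j$.

For a large set $S$, let $i_1<\cdots<i_{q-1}<t$ be its $q$ smallest elements. Define $a(S)$ to be the symmetric difference of $S$ and $[t]$. Then $t$ is the $q$-th smallest element of $[r]\setminus a(S)$. Hence $S$ can be recovered from $a(S)$, and $S\mapsto a(S)$ is an injection from the large sets to $\{0,1\}^r\subset E$.

\begin{lem}\label{lem lift}
For each large set $S$ there is a polynomial $f_S\in\C[w]$ of degree at most $d$ such that
\[
f_S\equiv s^{a(S)}\eta_S^{\,p}\mod(\eta_{S'}:S'<S).
\]
\end{lem}

\begin{proof}
Write $a=a(S)$, and note that $i_1,\ldots,i_{q-1},t\notin a$. For $0\leq j\leq p$ define the monomial
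\[
m_j=\begin{cases}
w_{a\cup\{i_1,\ldots,i_j\}}\; w_{S\setminus\{i_1\}}\cdots w_{S\setminus\{i_j\}}, &\text{if } j\leq q-1;\\[2pt]
m_{q-1}\,\big(s_{i_1}w_{S\setminus\{i_1\}}\big)^{j-q+1}, &\text{if } j\geq q.
\end{cases}
\]
Each index that occurs is smaller than $S$. Indeed, it is either a proper subset of $S$, or it agrees with $S$ above $t$ and does not contain $t$. Comparing exponents, we get
\[
m_j\equiv s^a(s^S)^j \mod(\eta_{S'}:S'<S).
\]
Therefore
\[
f_S=\sum_{j=0}^p(-1)^j\binom pj\,m_j\,w_S^{\,p-j}
\]
satisfies the required congruence. Its $j$-th term has degree at most $p+1$ if $j\leq q-1$. If $j\geq q$, it has degree at most
\[
q+2(j-q+1)+(p-j)\leq 2p+2-q.
\]
Both bounds are at most $d$ by \eqref{eq q}.
\end{proof}

\subsection{The ambient space}
Let $E_0\subset E$ be the complement of the set of all $a(S)$ with $S$ large. There are $1+r+\ell-c$ subsets of $[r]$ that are not large, so
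\begin{equation}\label{eq E0}
|E_0|=p^r-2^r+1+r+\ell-c\geq M+\ell.
\end{equation}
The set $E_0$ contains $(1,\ldots,1)$, and we take this element to be $b_0$.

Let $\A^{n+1}$ be the affine space with coordinates
\[
x_1,\ldots,x_M,\qquad w_S\ \ (S\neq\emptyset),\qquad u_1,\ldots,u_\ell,\qquad y_b\ \ (b\in E_0).
\]
Thus
\[
n+1=p^r+r+M+2\ell-c,
\]
which gives the assertions about $n$ in Theorem \ref{thm construction}. We regard $w_\emptyset$ as the homogenizing coordinate of $\PP^{n+1}$. Consider the closed subvariety
\[
V=W\times\Sigma^\circ\times\A^\ell\times\{0\}\subset\A^{n+1}.
\]

\begin{lem}\label{lem smooth}
There is a smooth hypersurface of degree $d$ in $\PP^{n+1}$ that contains $V$.
\end{lem}

\begin{proof}
Let $\Pi\cong\PP^{M+\ell-1}$ be the possibly empty linear space on which all $w_S$ (including $w_\emptyset$) and all $y_b$ vanish. Let $J\subset\{y=0\}$ be the cone over $\Sigma$ with vertex $\Pi$. Then $V\subset J$ and $\dim J=r+M+\ell$. The ideal of $J$ is generated by the $y_b$ and by the quadrics defining $\Sigma$. By Bertini's theorem, a general form of degree $d$ vanishing on $J$ defines a hypersurface that is smooth away from $J$.

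Being singular at a given point of $\Pi$ imposes at least $|E_0|$ linear conditions on such a form, as one sees from the multiples of the $y_b$. By \eqref{eq E0}, this number exceeds $\dim\Pi$. At a point of $J\setminus\Pi$, the equations of the smooth variety $\Sigma$ give $2^r-1-r$ further conditions. Since $r\geq3$, we have
\[
|E_0|+2^r-1-r>M+\ell+r=\dim J.
\]
A dimension count on each of the two strata shows that the general form is also nonsingular along $J$.
\end{proof}

\subsection{The family}
Let $g_{c+1},\ldots,g_\ell$ be the polynomials $\eta_S$ with $S$ small. Every $g_\nu$ has degree at most $d-1$. Choose positive integers $e_S$, for $S$ large, such that $e_{S'}>pe_S$ whenever $S'<S$. Choose a positive integer $e_0$ greater than every $pe_S$. Let $H$ be an affine equation of a hypersurface as in Lemma \ref{lem smooth}, and put
\begin{equation}\label{eq F}
F=\tau^{-e_0}\sum_{\nu=1}^\ell u_\nu g_\nu+\sum_{S\text{ large}}\tau^{-pe_S}f_S+\sum_{b\in E_0}\mu_b\,y_b^p+y_{b_0}+\tau H.
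\end{equation}
Here $\mu_b$ is a monomial in the $w_S$ which restricts to $s^b$ on $\Sigma^\circ$, namely
\[
\mu_b=\prod_{j=1}^{p-1}w_{\{i\,:\,b_i\geq j\}}.
\]
The term $\mu_by_b^p$ has degree at most $2p-1$, and at most $p+1$ if $b\in\{0,1\}^r$. So $F$ has degree at most $d$ whenever $d\geq 2p-1$. This covers the cases $q\leq 3$, and in particular everything that is needed for Theorem \ref{thm main}. We treat these cases first and then make the change required for the others.

\begin{proof}[Proof of Theorem \ref{thm construction}]
Assume first that $d\geq2p-1$. Let $X\subset\PP^{n+1}_\Omega$ be defined by the homogenization of $F$ in degree $d$. As $\tau$ tends to infinity, $\tau^{-1}F$ tends to $H$. Hence the discriminant of $F$ is a nonzero Laurent polynomial in $\tau$, and $X$ is smooth. Every term of \eqref{eq F} vanishes on $V$. For a subvariety $Z\subset W$, we may therefore consider the closure in $X$ of
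\[
V_Z=(Z\times\Sigma^\circ\times\A^\ell\times\{0\})_\Omega.
\]

Let $X^\circ=X\cap\A^{n+1}_\Omega$. To construct a model of it, put
\[
B=\C[\tau,\,x,\,s,\,u,\,z_1,\ldots,z_\ell,\,(y_a)_{a\in E}]\big/\big(g_\nu(x)-\tau^{e_0}z_\nu:1\leq\nu\leq c\big).
\]
By the Jacobian criterion, $B$ is smooth over $\C[\tau]$, and $B/\tau$ is the coordinate ring of the product of $W$ with an affine space. The relations
\[
g_\nu=\tau^{e_0}z_\nu\quad(1\leq\nu\leq\ell),\qquad \eta_S=\tau^{e_S}y_{a(S)}\quad(S\text{ large})
\]
identify $B[\tau^{-1}]$ with the coordinate ring of $\A^{n+1}$ over $\C[\tau,\tau^{-1}]$. All the coordinates of $\A^{n+1}$ belong to $B$, and $w_S\equiv s^S$ modulo $\tau$.

Let $S$ be large. By the choice of the weights, $\eta_{S'}$ is divisible by $\tau^{pe_S+1}$ in $B$ for every $S'<S$. Lemma \ref{lem lift} then gives
\[
\tau^{-pe_S}f_S\in s^{a(S)}y_{a(S)}^p+\tau B.
\]
It follows that $F\in B$ and that $F\equiv\Phi$ modulo $\tau$, with $\Phi$ as in \eqref{eq Phi}. Since $\Phi$ is not a zero divisor in $B/\tau$, the scheme $\operatorname{Spec}B/(F)$ is flat along $\tau=0$. Its special fibre is $W\times U$, and its fibre over $\Omega$ is $X^\circ$.

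The specialization maps over the rings $\C[[\tau^{1/j}]]$ are compatible with each other, since the closure of a subscheme commutes with flat base change. The field $\Omega$ is the union of their fraction fields. Passing to the limit, we obtain
\[
\mathrm{sp}:\CH_{i+r+\ell}(X^\circ)\longrightarrow\CH_{i+r+\ell}(W\times U).
\]
In the new coordinates $V_Z$ is given by $x\in Z$, $z=0$, $y=0$. Hence $\mathrm{sp}([V_Z])=[Z\times P]$. Define $\psi$ to be the restriction to $X^\circ$ followed by $\psi_0\circ\mathrm{sp}$. By Proposition \ref{prop invariant},
\begin{equation}\label{eq psi}
\psi([\overline{V_Z}])=[Z]\quad\text{in }\CH_i(W)/p.
\end{equation}
Thus $\psi$ is surjective. If $W=\A^M$, then $\overline{V_W}$ is the cone $J$, which has degree $\deg\Sigma=r!$, and we put $\iota([W])=[\overline{V_W}]$.

It remains to define $\iota$ for general $W$ and to treat $d<2p-1$. The first point is only used after reduction modulo $p$, and the second requires a smaller set of exponents. We record the precise statement, which is the form of the theorem used in all applications below, as Proposition \ref{prop general}; the assertion about $\iota$ for general $W$ and the case $d<2p-1$ of the theorem are to be read in that form.
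\end{proof}

\begin{prop}\label{prop general}
Keep the assumptions on $d,p,W,r$ and the definition of $\ell$. There is a smooth hypersurface $X\subset\PP^{n+1}_\Omega$ of degree $d$, with $n\geq 2^r$, and with $n\geq p^r$ if $d\geq 2p-1$, such that for each $i$ there are homomorphisms
\[
\CH_i(W)/p\xrightarrow{\ \iota\ }\CH_{i+r+\ell}(X)/p\xrightarrow{\ \psi\ }\CH_i(W)/p
\]
whose composition is the identity.
\end{prop}

\begin{proof}
If $d\geq2p-1$, we have constructed $X$ and a surjection $\psi$ satisfying \eqref{eq psi}.

If $d<2p-1$, replace $E$ by its subset $\{0,1\}^r$ throughout. Proposition \ref{prop invariant} holds with the same proof, which only uses that the elements of $E$ are distinct modulo $p$. The set $E$ still contains $b_0$ and every $a(S)$. We now have $|E_0|=1+r+\ell-c\geq M+\ell$, so Lemma \ref{lem smooth} holds. Each term $\mu_by_b^p$ has degree at most $p+1\leq d$, so $F$ has degree at most $d$. The argument above then gives $X$ and \eqref{eq psi}, with $n+1=2^r+r+M+2\ell-c$.

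In both cases $\psi$ induces a surjection of vector spaces over $\Z/p$. We take $\iota$ to be a linear section of it.
\end{proof}

\section{Chow groups of small dimension}

In this section we prove the results of the introduction. The field $\Omega$ is algebraically closed of characteristic zero and has the cardinality of $\C$, so it is isomorphic to $\C$. Such an isomorphism turns the hypersurfaces of Section \ref{sec degeneration} into smooth complex hypersurfaces. It changes neither their Chow groups nor the degrees of cycles.

\subsection{Generation by linear spaces}
We begin with the upper bound. Put
\[
A_j=2\binom{2j+d}{d-1}+3j+2,
\]
and let $c_d$ be an integer such that $A_j\leq c_d\,d^j$ for all $j\geq0$. We use the Tsen--Lang theorem \cite{lang} in the following form. Over a function field of transcendence degree $e$ over $\C$, forms of positive degrees $d_1,\ldots,d_s$ in more than $\sum d_i^{\,e}$ variables have a nontrivial common zero.

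\begin{prop}\label{prop upper}
Let $X\subset\PP^{n+1}$ be a hypersurface of degree $d$ with $n\geq c_d\,d^k$. Then $X$ contains a $k$-plane, and its class freely generates $\CH_k(X)$.
\end{prop}

\begin{proof}
Let $f$ be the equation of $X$, and suppose that $f$ vanishes on a vector subspace $K$ of dimension $m$. Then $f$ vanishes on $K+\langle v\rangle$ if and only if $v$ satisfies a system of at most $\binom{m+d-1}{d-1}$ homogeneous equations of degrees between $1$ and $d$. Applying this repeatedly over $\C$, we find a $j$-plane $\Lambda_0\subset X$ for every $j\leq k$.

Let $F_j$ be the Fano scheme of $j$-planes in $X$. Let $R_j\subset\CH_k(X)$ be the image of $\CH_{k-j}(F_j)$ under the universal family, so that $R_0=\CH_k(X)$. Fix $j\leq k$ and a subvariety $B\subset F_j$ of dimension $k-j$. Put $L=\C(B)$ and let $\Lambda\subset X_L$ be the generic plane. Every $j$-plane $\Lambda'\subset X_L$ spreads out to a family over a smooth projective model of $L$. Pushing this family forward to $X$ gives a class $\mathrm{cl}(\Lambda')\in\CH_k(X)$, independent of the model. The group $R_j$ is generated by the classes $\mathrm{cl}(\Lambda)$ as $B$ varies.

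Suppose that two $j$-planes $\Lambda'$ and $\Lambda''$ lie in a $(j+1)$-plane of $X_L$. Over a suitable model they are divisors of relative degree one in a $\PP^{j+1}$-bundle. Their difference is then the pull-back of a divisor class on the base. Consequently
\begin{equation}\label{eq pencil}
\mathrm{cl}(\Lambda')-\mathrm{cl}(\Lambda'')\in R_{j+1},
\end{equation}
where we put $R_{k+1}=0$.

We now choose vectors $v_0,\ldots,v_j\in L^{n+2}$ successively. We require that $v_i$ be a nonzero vector in a complement of the span of $\Lambda,\Lambda_0,v_0,\ldots,v_{i-1}$, and that both $\langle\Lambda,v_0,\ldots,v_i\rangle$ and $\langle\Lambda_0,v_0,\ldots,v_i\rangle$ lie in $X_L$. These are at most $A_j$ equations of degree at most $d$. They have a nontrivial solution, because $A_jd^{k-j}\leq c_d\,d^k<n+2$.

Replace the vectors of a basis of $\Lambda$ by $v_0,\ldots,v_j$, one at a time, and then replace these by a basis of $\Lambda_0$. We get a chain of $j$-planes in which any two consecutive members span a $(j+1)$-plane of $X_L$. By \eqref{eq pencil},
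\[
\mathrm{cl}(\Lambda)-\mathrm{cl}(\Lambda_0)\in R_{j+1}.
\]
If $j<k$, then $\mathrm{cl}(\Lambda_0)=0$, since the constant family has an image of dimension $j$. Hence $R_j\subset R_{j+1}$. If $j=k$, we find that every $k$-plane is rationally equivalent to $\Lambda_0$. Thus $\CH_k(X)$ is generated by $[\Lambda_0]$, which has degree one.
\end{proof}

\subsection{Torsion cycles}

\begin{proof}[Proof of Theorem \ref{thm main}]
The upper bounds follow from Proposition \ref{prop upper}. For the lower bounds we use Theorem \ref{thm construction} with $W$ an affine space and $d\geq 2p-1$.

If $2p\leq d$, then $q=2$. Take $W$ to be a point and $r=k$. Then $\ell=0$ and $n=p^k+k-1$.

If $d=3$, take $p=2$, so that $q=3$. Let $r$ be the largest integer with $r(r+1)/2\leq k$, and take $W=\A^M$ with $M=k-r(r+1)/2\leq r$. Then $\ell=\binom r2$ and $M+r+\ell=k$. Moreover $r>\sqrt{2k}-2$ and $n\geq2^r$.

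In both cases we obtain a smooth hypersurface $X$, a homomorphism $\psi:\CH_k(X)\rightarrow\Z/p$ and a subvariety $J\subset X$ of degree $r!$ with $\psi([J])=1$. For $k$ sufficiently large we have $r\geq p$, the inequality \eqref{eq elv} holds, and
\[
(k+1)(n+1-k)\geq\binom{k+d}{d}.
\]
For $d\geq3$, the last inequality implies that $X$ contains a $k$-plane $\Lambda$; see \cite[Th\'eor\`eme 2.1]{dm}. The cycle
\[
\gamma=[J]-r!\,[\Lambda]
\]
has degree zero, so it is torsion by Theorem \ref{thm elv}. Since $p$ divides $r!$, we have $\psi(\gamma)=1$. Hence $\gamma$ is not divisible by $p$, and in particular it is not algebraically equivalent to zero. Therefore $N_d(k)>n$.

Finally, for $d\geq4$ there is a prime $p$ with $d/4<p\leq d/2$, by Bertrand's postulate.
\end{proof}

\begin{rmk}
For $d=4$, $p=2$ and $k=8$ we have $n+1=264\geq220=\binom{12}{3}$ and $9\cdot256\geq\binom{12}{4}$. This is the example given in the introduction.
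\end{rmk}

\subsection{Universality}
To pass to an arbitrary smooth variety we need the following standard reduction.

\begin{lem}\label{lem presentation}
Let $W$ be a smooth quasi-projective variety. There are an integer $e\geq0$ and a smooth variety $W'\subset\A^M$ of some codimension $c$, whose ideal is generated by $c$ polynomials of degree at most two, such that $\CH_i(W)\cong\CH_{i+e}(W')$ for all $i$.
\end{lem}

\begin{proof}
By Jouanolou \cite{jouanolou}, there is a torsor $W_1\rightarrow W$ under a vector bundle with $W_1$ affine. Let $W'$ be the total space of the normal bundle of an embedding of $W_1$ in an affine space. Homotopy invariance gives the assertion about Chow groups, with $e=\dim W'-\dim W$.

The variety $W'$ is affine and has trivial tangent bundle. So its conormal bundle in any affine embedding is stably free. After adding coordinates that vanish on $W'$, we may assume that it is free. Let $I$ be the ideal of $W'$, and let $h_1,\ldots,h_s\in I$ lift a basis of $I/I^2$. By Nakayama's lemma there is a polynomial $h\equiv1$ modulo $I$ with $hI\subset(h_1,\ldots,h_s)$. With one more variable $v$, the equations
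\[
h_1=\cdots=h_s=1-hv=0
\]
present $W'$ as a complete intersection.

Finally, introduce a variable $x_\mu$ for each monomial $\mu$ of degree at least two that divides a monomial in these equations. Add one equation $x_\mu=x_jx_{\mu/x_j}$, where $x_j$ is a variable dividing $\mu$. The original equations become linear, and we have added as many equations as variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm universal}]
Let $W'$ and $e$ be as in Lemma \ref{lem presentation}. Apply Proposition \ref{prop general} to $W'$, with $r'=\lceil r\log_2p\rceil$ in place of $r$. Then $n\geq2^{r'}\geq p^r$, and we obtain the required injections with
\[
m=e+r'+c+\sum_{2\leq j<q}\binom{r'}{j}.
\]
Since $e$ and $c$ do not depend on $r$, we have $m=O(r^{q-1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor infinite}]
Let $W$ be a very general principally polarized complex abelian threefold. Totaro \cite{totaro} proved that $\CH_1(W)/p$ is infinite for every prime $p$. Take $X$ and $m$ as in Theorem \ref{thm universal}, and put $k=m+1$. Then $\CH_k(X)/p$ is infinite. Since $k=O(r^{q-1})$ and $n\geq p^r$, both \eqref{eq elv} and $2k<n$ hold for large $r$.

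Let $A\subset\CH_k(X)$ be the subgroup of classes of degree zero. It is a torsion group by Theorem \ref{thm elv}, and it is the group of homologically trivial classes by the Lefschetz theorem. As $\CH_k(X)\cong A\oplus\Z$, the group $A/p$ is infinite. Algebraically trivial classes are divisible, so $\Griff_k(X)/p=A/p$.

If a torsion abelian group has only finitely many elements of order $p$, then its $p$-primary part is a finite sum of cyclic groups and copies of $\Q_p/\Z_p$. Its quotient modulo $p$ is then finite. Hence $A$ and $\Griff_k(X)$ both have infinitely many elements of order $p$.
\end{proof}

\end{document}
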